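\documentclass[a4paper, reqno]{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Z{{\mathbb{Z}}}
\def\Rl{{\mathbb{R}}}
\def\T{{\mathbb{T}}}
\def\F{{\mathbb{F}}}
\def\cL{{\mathcal{L}}}
\def\sR{{\mathscr{R}}}
\def\SL{{\mathrm{SL}}}
\def\PSL{{\mathrm{PSL}}}
\def\re{\operatorname{Re}}

\begin{document}

\title{Failure of de Leeuw's restriction theorem in $\PSL_2(\Rl)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We show that de Leeuw's restriction theorem for Fourier multipliers
  fails for the lattice $\PSL_2(\Z)$ in $\PSL_2(\Rl)$. More
  generally, for every nonamenable discrete subgroup $H$ of
  $\PSL_2(\Rl)$ there is a bounded smooth function on $\PSL_2(\Rl)$
  which is a completely bounded $L^p$-multiplier for all $3/2<p<3$,
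  and whose restriction to $H$ is an $L^p$-multiplier only for $p=2$.
\end{abstract}

\maketitle

Let $G$ be a unimodular group with left regular representation
$\lambda$, and let $L^p(\cL G)$ be the $L^p$-space of its von Neumann
algebra with the Plancherel trace $\tau$. For a bounded continuous
function $m$ on $G$, write $\|m\|_{M_p(G)}$ for the norm of the map
$\lambda(F)\mapsto\lambda(mF)$ on $L^p(\cL G)$. The restriction
problem asks whether
\begin{equation}
  \label{Restr}
  \|m|_H\|_{M_p(H)}\leq C\,\|m\|_{M_p(G)}
\end{equation}
for a discrete subgroup $H$, with $C$ independent of $m$. In 1965,
K.~de Leeuw~\cite{dL} proved this, with $C=1$, for $G=\Rl^n$, and
S.~Saeki~\cite{Sa} later covered all abelian groups. In 2015,
M.~Caspers, J.~Parcet, M.~Perrin and \'E.~Ricard~\cite{CPPR}
obtained~\eqref{Restr} when $H$ is amenable, and also when $G$ has
small neighbourhoods of the identity which are almost invariant under
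conjugation by $H$. Neither condition holds for $\SL_n(\Z)$ in
$\SL_n(\Rl)$. For such pairs, M.~Caspers, B.~Janssens,
A.~Krishnaswamy-Usha and L.~Miaskiwskyi~\cite{CJKM}
proved~\eqref{Restr} with a constant depending on the support of $m$.
Whether this dependence can be removed has, to our knowledge, remained
open for every lattice in a noncompact simple Lie group.

The analogue of~\eqref{Restr} for completely bounded Herz--Schur
multipliers of the Schatten classes $S^p$ is always true, and on
amenable groups these are the same as completely bounded Fourier
multipliers~\cite{NR,CS}. Very recently, A.~Gonz\'alez-P\'erez,
J.~Parcet, J.~P\'erez Garc\'ia and S.~Wang~\cite{GPPW} showed that the
two classes differ on free groups; see also~\cite{Ar}. Examples of
this kind can be turned into counterexamples to~\eqref{Restr} in
semidirect products (Remark~\ref{Semidirect}), but they do not produce
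Fourier multipliers on a simple Lie group. The positive result closest
to ours is that of~\cite{GLP}, where ball multipliers are bounded on
mixed-norm spaces over free groups for $3/2<p<3$. This range goes back
to the work of G.~Kuhn~\cite{Ku} and of M.~Bo\.zejko and
G.~Fendler~\cite{BF} on radial functions.

Our purpose is to disprove~\eqref{Restr} for the modular group. The
following theorem is obtained by combining Theorems~\ref{Upper}
and~\ref{Lower}.

\begin{theorem}
  \label{Main}
  Let $G=\PSL_2(\Rl)$ and let $H$ be a nonamenable discrete subgroup,
  for instance $\PSL_2(\Z)$. There is a bounded function
  $m\in C^\infty(G)$ which is a completely bounded multiplier of
  $L^p(\cL G)$ for every $3/2<p<3$, while $\|m|_H\|_{M_p(H)}=\infty$
  for every $p\neq2$.
\end{theorem}

Together with~\cite{CPPR}, this shows that for $3/2<p<3$, $p\neq2$, a
discrete subgroup of $\PSL_2(\Rl)$ satisfies~\eqref{Restr} if and only
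if it is amenable. We do not settle the remaining exponents for this
group, nor the case of higher rank. The proof of Theorem~\ref{Main}
closes Section~\ref{sec:lower}.

The method comes from the solution of Krein's problem by D.~Potapov
and F.~Sukochev~\cite{PS}. They expand a symbol in imaginary powers,
which separates its variables, and then bound the imaginary powers by
a multiplier theorem for UMD spaces. In Section~\ref{sec:upper} we do
this in the Kirillov model of $G$. In Section~\ref{sec:lower} we use
the same splitting of characters, along a long free product, to get a
bound from below.

Throughout, $\gamma=\frac12-\frac1p$. The constant $C$, and those
implicit in $\lesssim$ and $O(\cdot)$, depend at most on $p$.

\section{Fourier multipliers of a matrix entry}
\label{sec:upper}

From now on $G=\PSL_2(\Rl)$. Let $c(g)$ be the absolute value of the
lower left entry of $g\in G$. We shall study the smooth functions
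$$ m_N(g)=\exp\bigl(-(\log c(g)-N)^2\bigr),\quad N\in\Rl, $$
with $m_N(g)=0$ when $c(g)=0$.

\begin{theorem}
  \label{Upper}
  If\/ $3/2<p<3$, then $m_N$ is a completely bounded multiplier of
  $L^p(\cL G)$, uniformly in $N\in\Rl$.
\end{theorem}

We recall the facts about $G$ which are needed. Let $\sR$ consist of
the principal series representations, indexed by $s>0$, and the
discrete series, indexed by $s=1,3,5,\ldots$ In the latter case we take
the direct sum of the two representations of weights $\pm(s+1)$. Let
$d\rho$ be Lebesgue measure on the first family and counting measure
on the second. By the Plancherel theorem~\cite{Kn},
\begin{equation}
  \label{Planch}
  \|\lambda(F)\|_p^p=\int_{\sR}\|\rho(F)\|_{S^p}^p\,\omega(\rho)\,d\rho,
\end{equation}
where $\omega$ is a constant multiple of $s\tanh(\pi s/2)$ on the
first family and of $s$ on the second. Put
$$ n(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\quad
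a(c)=\begin{pmatrix}c&0\\0&c^{-1}\end{pmatrix},\quad
w=\begin{pmatrix}0&-1\\1&0\end{pmatrix}. $$
In the Kirillov model (see~\cite{CPS,BM}), each $\rho\in\sR$ acts on
$L^2(\Rl^\times,dy/|y|)$ by
$$ \rho(n(b))f(y)=e^{2\pi iby}f(y),\qquad \rho(a(c))f(y)=f(c^2y), $$
$$ \rho(w)f(y)=\int|yy'|^{1/2}\,
\psi^{\operatorname{sgn}(yy')}_\rho\bigl(4\pi|yy'|^{1/2}\bigr)
f(y')\,\frac{dy'}{|y'|},\quad f\in C_c^\infty(\Rl^\times). $$
For the principal series,
$$ \psi^+_\rho=\frac{\pi\,(J_{-is}-J_{is})}{i\sinh(\pi s/2)},\qquad
\psi^-_\rho=4\cosh(\pi s/2)\,K_{is}, $$
and for the discrete series, $\psi^+_\rho=2\pi(-1)^{(s+1)/2}J_s$ and
$\psi^-_\rho=0$. Here $J$ and $K$ are the Bessel functions.

Given a sign $\epsilon$ and $\rho,\rho'\in\sR$ with indices $s,s'$, set
$$ e_\rho(r)=\omega(\rho)^{1/2}\psi^\epsilon_\rho(e^r),\qquad
M(z)=\int_\Rl e^{zr}e_\rho(r)e_{\rho'}(r)\,dr,\quad 0<\re z<1. $$
Each $e_\rho$ is real and bounded. Let $Q=1+s+s'$. Let
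$\Delta=1+|s-s'|$ if $\rho$ and $\rho'$ belong to the same series, and
$\Delta=Q$ otherwise. Note that $\Delta\leq Q/4$ implies
$s,s'\geq3Q/8>1$.

\begin{proof}[Proof of Theorem~\ref{Upper}]
  Since $m_N$ is real, by duality we may assume $2\leq p<3$. We
  estimate the norm. The argument is unchanged when $F$ has matrix
  coefficients, which gives complete boundedness.

  We first compute the multiplier in the Kirillov model. Almost every
  $g$ is uniquely of the form $n(b)\,w\,a(c)\,n(b')$ with $c=c(g)>0$,
  and Haar measure is $c\,dc\,db\,db'$. To $F\in L^2(G)$ assign
  $$ h(y,y',r)=c\,|yy'|^{1/2}\iint F\bigl(n(b)wa(c)n(b')\bigr)
  e^{2\pi i(by+b'y')}\,db\,db', $$
  where $c=4\pi|yy'|^{1/2}e^{-r}$. This is a unitary map onto
  $L^2(|yy'|^{-1}dy\,dy'\,dr)$. It turns multiplication by $m_N$ into
  multiplication by $e^{-(u-r)^2}$, where
  \begin{equation}
    \label{Udef}
    u=u(y,y')=\tfrac12\log|y|+\tfrac12\log|y'|+\log4\pi-N.
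  \end{equation}
  It suffices to treat each of the four quadrants of the
  $(y,y')$-plane separately. Fix one, and let $\epsilon$ be the sign
  of $yy'$ on it. If $h$ is smooth and compactly supported, then
  $F\in L^1(G)$, and the formulae above show that $\rho(F)$ has kernel
  $$ \rho(F)(y,y')=\omega(\rho)^{-1/2}\int_\Rl h(y,y',r)\,e_\rho(r)\,dr. $$
  Applying~\eqref{Planch} with $p=2$ to $h=\chi(y,y')h_1(r)$ and
  polarizing, we get
  $$ \langle h_1,h_2\rangle=\int_\sR\langle h_1,e_{\rho'}\rangle
  \langle e_{\rho'},h_2\rangle\,d\rho',\quad
  h_1,h_2\in L^1(\Rl)\cap L^2(\Rl). $$
  Take $h_1=h(y,y',\cdot)$ and $h_2(r)=e^{-(u-r)^2}e_\rho(r)$. Writing
  $\xi(\rho)=\omega(\rho)^{1/p}\rho(F)$ and
  $\eta(\rho)=\omega(\rho)^{1/p}\rho(m_NF)$, we obtain
  \begin{equation}
    \label{Kernel}
    \eta(\rho)(y,y')=\int_\sR k_{\rho,\rho'}(u)\,\xi(\rho')(y,y')\,d\rho',
  \end{equation}
  where, with $W=(\omega(\rho')/\omega(\rho))^\gamma$ and
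  $\Phi(z)=\sqrt\pi\,e^{z^2/4}$,
  $$ k_{\rho,\rho'}(u)=W\int_\Rl e^{-(u-r)^2}e_\rho(r)e_{\rho'}(r)\,dr
  =\frac1{2\pi i}\int_{\re z=1/8}\Phi(z)\,WM(z)\,e^{-zu}\,dz. $$
  We shall show that~\eqref{Kernel} defines a bounded operator on
  $L^p(\sR;S^p)$. The case $p=2$ then extends~\eqref{Kernel} to all
  $F\in C_c(G)$, and the theorem follows from~\eqref{Planch}.

  Split $WM=M_0+(WM-M_0)$, with $M_0$ as in Lemma~\ref{Mellin}.
  Accordingly, the operator splits as $T_0+T_1$.

  In $T_0$ we move the contour to $z=it$, $t\in\Rl$. By~\eqref{Udef},
  $e^{-itu}$ is the product of a unimodular function of $y$ and one of
  $y'$, so it acts isometrically on $S^p$. Thus, on each series and
  for $s,s'\geq1$, the operator $T_0$ is an integral over $t$ of
  isometries composed with convolution by $(1+|s-s'|)^{it-1}$. By
  Lemma~\ref{Powers},
  $$ \|T_0\|\lesssim\int_\Rl e^{-t^2/4}\,
  \bigl|\Gamma(1-it)\sinh(\pi t/2)\bigr|\,\frac{(1+|t|)^2}{|t|}\,dt<\infty. $$

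  To estimate $T_1$, put $\beta=\gamma+\frac18$ and
  $$ B(\rho,\rho')=\frac1{\Delta^2}
  +\frac{\max(1,s^{-2\gamma})}{Q}\Bigl(\frac Q{1+s}\Bigr)^{\beta}. $$
  For $z=\sigma+it$ with $\sigma=\pm\frac18$, we have
  $$ |WM(z)-M_0(z)|\lesssim e^{C|t|}\,(Q\Delta)^\sigma B(\rho,\rho'). $$
  Indeed, if $\Delta\leq Q/4$, then $W=1+O(\Delta/Q)$ and we use both
  estimates of Lemma~\ref{Mellin}. If $\Delta>Q/4$, we bound the two
  terms separately, using~\eqref{Crude},~\eqref{MainTerm} and
  $W\lesssim\max(1,s^{-2\gamma})(Q/(1+s))^\gamma$. In both cases the
  residues of $\Phi WM$ are $\lesssim We^{-(s-s')^2/4}\lesssim B$.
  Lemma~\ref{Contour} with $u_0=\log(Q\Delta)$ now gives
  $$ \|T_1\xi(\rho)\|_{S^p}\lesssim
  \int_\sR B(\rho,\rho')\,\|\xi(\rho')\|_{S^p}\,d\rho'. $$

  It remains to see that the kernel $B$ is bounded on $L^p(\sR)$. For
  $\Delta^{-2}$ this is Schur's test. Observe that
  $\beta<\frac13<\frac1p$. For $s\geq1$, the second term of $B$ is
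  dominated by $s^{-\beta}(s+s')^{\beta-1}$. This kernel is
  homogeneous of degree $-1$, and it is bounded on $L^p$ because
  $\int_0^\infty(1+x)^{\beta-1}x^{-1/p}dx<\infty$ (sums over the
  discrete series are comparable to integrals). For $s<1$, the second
  term is dominated by $s^{-2\gamma}(1+s')^{\beta-1}$. Its second
  factor lies in $L^{p'}(\sR)$, and its first factor lies in
  $L^p(0,1)$ since $2\gamma p=p-2<1$.
\end{proof}

\begin{remark}
  \label{Semidirect}
  Outside the class of simple groups, the positive half of the argument
  is much easier and covers all exponents (compare~\cite{GP}). Let
  $G'=M_2(\Rl)\rtimes\SL_2(\Rl)$, the action being left
  multiplication. The invertible matrices form a product
  $\SL_2(\Rl)\times\Rl^\times$, so
  $\cL G'=B(L^2(\SL_2(\Rl)))\,\bar\otimes\,L^\infty(\Rl^\times)$, and
  $(v,g)\mapsto m_N(g)$ acts as the Schur multiplier $m_N(gg'^{-1})$.
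  If $(c,d)$ and $(c',d')$ are the lower rows of $g$ and $g'$, then
  $$ c(gg'^{-1})^{it}=|d|^{it}\,|d'|^{it}\,|c/d-c'/d'|^{it}. $$
  By the continuous form of~\cite[Lemma~5]{PS}, this Schur multiplier
  has norm $\lesssim1+|t|$ on $S^p$. Hence the $m_N$ are uniformly
  bounded on $L^p(\cL G')$ for all $1<p<\infty$. With
  Theorem~\ref{Lower}, it follows that~\eqref{Restr} fails for
  $\SL_2(\Z)\subset G'$ whenever $1<p<\infty$, $p\neq2$.
\end{remark}

We turn to the three lemmas used above. The first two rest on the UMD
property of $S^p$.

\begin{lemma}
  \label{Contour}
  Let $R$ be meromorphic near the strip $|\re z|\leq\frac18$ and
  rapidly decreasing at infinity in it. Suppose that its poles there
  are finite in number, simple and purely imaginary, that the moduli
  of the residues sum to at most $B$, and that for some $u_0\in\Rl$
  $$ |R(\sigma+it)|\leq B\,e^{\sigma u_0}e^{-t^2/8},\quad
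  \sigma=\pm\tfrac18,\ t\in\Rl. $$
  If $k(u)=\frac1{2\pi i}\int_{\re z=1/8}R(z)e^{-zu}dz$, then
  $k(u(y,y'))$ is a Schur multiplier of $S^p$, $1<p<\infty$, with
  completely bounded norm $\lesssim B$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{Contour}]
  For $u<u_0$ move the contour to $\re z=-\frac18$. This gives
  $$ k(u)=1_{\{u<u_0\}}\sum_j e^{-z_ju}\operatorname{Res}_{z_j}R+k_0(u), $$
  where $|k_0(u)|+|k_0'(u)|\lesssim Be^{-|u-u_0|/8}$ for $u\neq u_0$.
  Thus $k_0$ has total variation $\lesssim B$, and it is an integral of
  the functions $1_{\{u<v\}}$, $v\in\Rl$, against a measure of mass
  $\lesssim B$. By~\eqref{Udef}, each $1_{\{u<v\}}$ becomes a
  triangular truncation after a substitution
  $y'\mapsto\mathrm{const}/y'$. So it is completely bounded on $S^p$
  uniformly in $v$ (see~\cite[Section~5.4]{HNVW}). Each $e^{-z_ju}$
  acts isometrically.
\end{proof}

\begin{lemma}
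  \label{Powers}
  For $1<p<\infty$ and real $t\neq0$, convolution with
  $\phi(x)=(1+|x|)^{it-1}$ has norm $\lesssim(1+|t|)^2/|t|$ on
  $L^p(\Rl;S^p)$ and on $\ell^p(2\Z+1;S^p)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{Powers}]
  Split the integral $\hat\phi(\zeta)=2\int_0^\infty\phi(x)\cos(x\zeta)\,dx$
  at $x=1/|\zeta|$. In the first part, replacing the cosine by $1$
  costs $O(1)$ and leaves $O(1/|t|)$. The second part is $O(1+|t|)$ by
  integration by parts. Since
  $$ (x\phi)'=it\,\phi+(1-it)(1+|x|)^{it-2}, $$
  we conclude that
  $|\hat\phi(\zeta)|+|\zeta\hat\phi'(\zeta)|\lesssim(1+|t|)^2/|t|$. The
  first assertion follows from the Mikhlin theorem for UMD
  spaces~\cite{Bo,HNVW}. For the second, apply the first to step
  functions; the resulting error in the kernel is
  $O((1+|t|)(1+|x|)^{-2})$.
\end{proof}

\begin{lemma}
  \label{Mellin}
  Let $\rho,\rho'\in\sR$, with $s\neq s'$ if both are principal. Then
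  $M$ continues meromorphically to the strip $|\re z|\leq\frac18$,
  with at most exponential growth. It has poles there only if $\rho$
  and $\rho'$ are both principal. These are simple, lie at
  $i(\pm s\pm s')$, and have uniformly bounded residues. For
  $z=\sigma+it$, $\sigma=\pm\frac18$,
  \begin{equation}
    \label{Crude}
    |M(z)|\lesssim e^{C|t|}(Q\Delta)^\sigma\Delta^{-1}.
  \end{equation}
  If moreover $\Delta\leq Q/4$, then
  \begin{equation}
    \label{Fine}
    |M(z)-M_0(z)|\lesssim e^{C|t|}(Q\Delta)^\sigma(\Delta^{-2}+Q^{-1}).
  \end{equation}
  Here $M_0=0$ unless $\epsilon=+$, $s,s'\geq1$ and $\rho,\rho'$ lie
  in the same series. In that case, for a constant $\kappa$ depending
  only on the series,
  \begin{equation}
    \label{MainTerm}
    M_0(z)=\kappa\,\Gamma(1-z)\sin(\pi z/2)\,s^z\Delta^{z-1}.
  \end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{Mellin}]
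  Put $\nu_s=|\Gamma(1+is)|=(\pi s/\sinh\pi s)^{1/2}$. Up to absolute
  constants, which we omit, the nonzero functions $e_\rho$ are
  $$ \frac{\nu_s}{i}\,(J_{-is}-J_{is}),\qquad
  (-1)^{(s+1)/2}\sqrt s\,J_s,\qquad\frac{K_{is}}{|\Gamma(is)|}, $$
  evaluated at $x=e^r$. As $r\to-\infty$, the second is $O(e^r)$. The
  other two equal $\alpha e^{isr}+\bar\alpha e^{-isr}+O_s(e^{2r})$
  with $|\alpha|$ independent of $s$. This proves the statement on
  poles. Let
  $$ A=\frac{2^{z-1}\Gamma(1-z)}{\pi},\qquad
  Y(a)=\frac{\Gamma\bigl(\frac{a+z}2\bigr)}{\Gamma\bigl(1+\frac{a-z}2\bigr)}. $$
  By~\cite[6.574.2, 6.576.4]{GR} and the reflection formula,
  \begin{align}
    \label{JJ}
    \int_0^\infty J_\mu J_{\mu'}\,x^{z-1}dx
    &=A\sin\frac{\pi(z+\mu-\mu')}2\;Y(\mu+\mu')\,Y(\mu-\mu'),\\
    \label{KK}
    \int_0^\infty K_\mu K_{\mu'}\,x^{z-1}dx
    &=\frac{2^{z-3}}{\Gamma(z)}\prod_{a=\mu\pm\mu'}
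      \frac{\pi\,Y(a)}{\sin\frac{\pi(z-a)}2}.
  \end{align}
  These give the growth statement. We order the indices so that
  $\re\mu\geq\re\mu'$. Then every argument $a$ of $Y$ has
  $\re a\in\{0,1,2,\ldots\}$.

  In the rest of this proof $\sigma=\pm\frac18$, and implicit
  constants may include a factor $e^{C|t|}$. We claim that
  \begin{equation}
    \label{Stirling}
    |Y(a)|\lesssim(1+|a|)^{\sigma-1},\qquad
    Y(a)=(a/2)^{z-1}+O(|a|^{\sigma-2})\ \ \text{if }|a|\geq1.
  \end{equation}
  For $|a|\geq8(1+|t|)$, Stirling's formula gives
  $Y(a)=(a/2)^{z-1}e^{\delta}$ with $|\delta|\leq C(1+|t|)^2/|a|$,
  which implies the claim. For smaller $|a|$ it suffices to show
  $|Y(a)|\lesssim1$. This follows from
  $|\Gamma(x+iy)|\leq|\Gamma(x)|$ and, for $x\geq\frac12$,
  $|\Gamma(x+iy)|\geq\Gamma(x)(\cosh\pi y)^{-1/2}$.

  By~\eqref{Stirling}, the product of the two factors $Y$ is always
  $O((Q\Delta)^{\sigma-1})$. Since
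  $\nu_s\lesssim(1+s)^{1/2}e^{-\pi s/2}$, the sine in~\eqref{JJ} times
  the two normalizing factors is $O(Q)$. In~\eqref{KK}, the
  normalizing factors divided by the two sines are $O(Qe^{-\Delta})$.
  This proves~\eqref{Crude}, and also~\eqref{Fine} for $\epsilon=-$.

  Now let $\epsilon=+$ and $\Delta\leq Q/4$. Put $S=s+s'$ and
  $D=s-s'$, and write $\simeq$ for equality up to the error
  in~\eqref{Fine}. Both $S/2$ and $\sqrt{ss'}$ equal
  $s(1+O(\Delta/Q))$. For the discrete series the signs cancel, and
  $$ M(z)=\sqrt{ss'}\,A\sin\frac{\pi z}2\,Y(S)\,Y(|D|)
  \simeq\frac1\pi\,\Gamma(1-z)\sin\frac{\pi z}2\,s^z\Delta^{z-1}. $$
  For the principal series, $M$ is a sum of four
  integrals~\eqref{JJ}. The two with $(\mu,\mu')=\pm(is,is')$
  contribute $O(Qe^{-\pi\min(s,s')})=O(e^{-Q})$. For the other two,
  use $\nu_s\nu_{s'}=2\pi\sqrt{ss'}\,e^{-\pi S/2}(1+O(e^{-Q}))$
  and~\eqref{Stirling} to get
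  $$ \nu_s\nu_{s'}\sin\frac{\pi(z\pm iS)}2\,Y(\pm iS)
  =\pi s^z\bigl(1+O(\Delta/Q)\bigr). $$
  Therefore
  \[
    M(z)\simeq\pi A\,s^z\bigl(Y(iD)+Y(-iD)\bigr)
    \simeq2\,\Gamma(1-z)\sin\frac{\pi z}2\,s^z\Delta^{z-1}.\qedhere
  \]
\end{proof}

\section{Restricted multipliers of a matrix entry}
\label{sec:lower}

We now show that the uniform bound of Theorem~\ref{Upper} is lost on
passing to a discrete subgroup.

\begin{theorem}
  \label{Lower}
  If $H$ is a nonamenable discrete subgroup of $G$ and $2<p\leq4$,
  then $\|m_N|_H\|_{M_p(H)}\to\infty$ as $N\to+\infty$.
\end{theorem}

The test elements are built in an abstract free group and then mapped
into $H$. We identify an element $h$ of a discrete group with
$\lambda(h)$. Let $s_1,s_2,s_3$ be the generators of
$\Z_2*\Z_2*\Z_2$, let $|\cdot|$ be the word length, and let $E$ be the
subgroup of words of even length. A reduced word in $E$ is
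\emph{admissible} if it begins with $s_1$ and ends with $s_2$. Given
integers $n,J\geq1$, let
$$ \F=E_1*\cdots*E_n*\langle u_1\rangle*\cdots*\langle u_J\rangle
*\langle v_1\rangle*\cdots*\langle v_J\rangle, $$
where the $E_i$ are copies of $E$ and the other factors are infinite
cyclic. Let $\Omega$ be the set of words $h=u_jh_1\cdots h_nv_k$ with
all $h_i\in E_i$ admissible. For such $h$, put
$$ \ell(h)=(J+1-j)+\tfrac12\sum_{i=1}^n|h_i|+k,\qquad\ell_0=n^2+J+1. $$
On the linear span of $\Omega$, let $P$ be the projection which keeps
the words with $\ell(h)=\ell_0$.

For $a,b\in\Rl^2$, let $a\wedge b=\det(a,b)$, and let $Z(a,b)$ be the
matrix of $x\mapsto(b\wedge x)\,a$. Its adjugate is $-Z(b,a)$, its
lower left entry is $(e_1\wedge a)(b\wedge e_1)$, and
\begin{equation}
  \label{RankOne}
  Z(a,b)\,Z(a',b')=(b\wedge a')\,Z(a,b').
\end{equation}

\begin{proof}[Proof of Theorem~\ref{Lower}]
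  Fix a large $n$, and take $J$ and $y$ from Lemma~\ref{Free}. Choose
  vectors $a_{ik},b_{ik}$ for $1\leq i\leq n$, $1\leq k\leq3$, and
  vectors $a'_j,b'_j,a''_j,b''_j$ for $1\leq j\leq J$. We require that
  they span pairwise distinct lines, other than $\Rl e_1$, from the
  set $\Lambda$ of Lemma~\ref{Mixing}. After rescaling, we may assume
  that
  $$ |a_{ik}\wedge a_{il}|=|b_{ik}\wedge b_{il}|=1,\quad k\neq l, $$
  $$ |(e_1\wedge a'_j)(b'_j\wedge a_{11})|
  =|(a_{n2}\wedge a''_j)(b''_j\wedge e_1)|=1. $$
  By Lemma~\ref{Mixing}, there are $g_{ik},g'_j,g''_j\in H$, depending
  on $L>0$, such that, up to sign and as $L\to\infty$,
  $$ e^{-L}g_{ik}\to Z(a_{ik},b_{ik}),\quad
  e^{-2(J+1-j)L}g'_j\to Z(a'_j,b'_j),\quad
  e^{-2jL}g''_j\to Z(a''_j,b''_j). $$
  The inverses, with the same normalizations, tend to the adjugates.
  Define a homomorphism $\theta_L:\F\to H$ by sending $s_ks_l\in E_i$
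  to $g_{ik}g_{il}^{-1}$, $u_j$ to $g'_j$, and $v_j$ to $g''_j$.

  Let $h\in\F$ be a nontrivial reduced word. By~\eqref{RankOne},
  $\theta_L(h)$ divided by a positive power of $e^L$ has a nonzero
  limit, since only wedges of distinct lines occur. Hence
  $\theta_L(h)\neq1$ for large $L$. So, for finitely supported $x$,
  each moment of $\theta_L(x^*x)$ eventually equals that of $x^*x$.
  The operator norms are bounded by the $\ell^1$-norm of the
  coefficients, and therefore
  \begin{equation}
    \label{Conv}
    \lim_{L\to\infty}\|\theta_L(x)\|_{L^p(\cL H)}=\|x\|_{L^p(\cL\F)}.
  \end{equation}

  If $h_i\in E_i$ is admissible, then
  $e^{-|h_i|L}\theta_L(h_i)\to\pm Z(a_{i1},a_{i2})$ by~\eqref{RankOne}
  and our normalization. Consequently, for every $h\in\Omega$,
  $$ e^{-2\ell(h)L}\,c(\theta_L(h))\to
  c_*:=\prod_{i=1}^{n-1}|a_{i2}\wedge a_{i+1,1}|>0, $$
  and $c_*$ does not depend on $h$. Define $L$ by
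  $N=2\ell_0L+\log c_*$. As $N\to+\infty$, the value
  $m_N(\theta_L(h))$ tends to $1$ if $\ell(h)=\ell_0$ and to $0$
  otherwise. Testing the multiplier on $\theta_L(y)$ and
  using~\eqref{Conv}, we get
  $$ \liminf_{N\to+\infty}\|m_N|_H\|_{M_p(H)}
  \geq\frac{\|Py\|_p}{\|y\|_p}\gtrsim n^\gamma. $$
  Since $n$ is arbitrary and $\gamma>0$, the theorem follows.
\end{proof}

\begin{lemma}
  \label{Mixing}
  Let $H$ be a nonamenable discrete subgroup of $G$. There is an
  infinite set $\Lambda$ of lines in $\Rl^2$ with the following
  property. If $a$ and $b$ span lines in $\Lambda$, then there are
  $g_L\in H$, $L>0$, with $e^{-L}g_L\to\pm Z(a,b)$ as $L\to\infty$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{Mixing}]
  The group $H$ is nonelementary, so it contains a Schottky subgroup
  $H_0$ of rank two. Let $\Lambda$ be the limit set of $H_0$ in the
  projective line. The geodesic flow, which is right multiplication by
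  $d_L=\operatorname{diag}(e^L,e^{-L})$, is topologically mixing on
  its nonwandering set $\{H_0g:\Rl ge_1,\Rl ge_2\in\Lambda\}$;
  see~\cite{Da}. Choose $H_0g$ and $H_0g'$ in this set with $ge_1=a$
  and $g'e_2=b$. By mixing, there are $x_L\to g$ and $x'_L\to g'$ such
  that $g_L:=x_Ld_L(x'_L)^{-1}\in H_0$. Then, up to sign,
  $e^{-L}g_L\to g\operatorname{diag}(1,0)\,g'^{-1}=-Z(a,b)$.
\end{proof}

The last lemma is needed for $p$ close to $2$, where the radial
examples of~\cite{Ku,BF} give nothing. We multiply $n$ free copies of
an almost radial element, and then use truncated Toeplitz matrices in
the spirit of~\cite{NR}.

\begin{lemma}
  \label{Free}
  Let $2<p\leq4$. For every large $n$ there are $J$ and a nonzero $y$
  in the linear span of $\Omega$ such that
  $\|Py\|_p\gtrsim n^\gamma\|y\|_p$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{Free}]
  We begin with a single copy of $E$. For $k\geq1$, let
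  $r_k=2^{-k}\sum_{|h|=2k}h$. By the spherical transform on the
  trivalent tree~\cite{FN}, the $r_k$ are jointly distributed as the
  functions
  \begin{equation}
    \label{Spherical}
    r_k(\theta)=\frac{\sin(2k+1)\theta-\frac12\sin(2k-1)\theta}{\sin\theta}
  \end{equation}
  on $[0,\pi]$, under a probability density comparable to
  $\sin^2\theta$. In particular, $\|r_k\|_\infty\lesssim k$ and
  $\|r_k\|_4^4\lesssim k$.

  Let $\Pi$ be the projection onto admissible words, and put
  $q_k=\Pi r_k$. By the theorem of T.~Mei and \'E.~Ricard~\cite{MR},
  the projection onto the words of a free product which begin (or end)
  in a given factor is bounded on $L^4$. Hence so is $\Pi$. We have
  $\frac16\leq\|q_k\|_2^2\leq\frac14$ by counting, and
  $\|q_k\|_\infty\leq\|r_k\|_\infty$ because the coefficients are
  nonnegative. Moreover,
  \begin{equation}
    \label{Peak}
    \|q_n\|_4^4\gtrsim n.
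  \end{equation}
  Indeed, for $2\leq k\leq2n-3$ there are $\gtrsim4^k$ pairs of words
  $h,h'$ of length $k$ which begin with $s_1$ and end with different
  letters. Each pair has $\gtrsim2^{2n-k}$ common continuations to
  admissible words of length $2n$. So the coefficient of $q_nq_n^*$ at
  $hh'^{-1}$ is $\gtrsim2^{-k}$, and every such $k$ contributes
  $\gtrsim1$ to $\|q_nq_n^*\|_2^2$.

  Fix, once and for all, $f,\chi\in C^\infty(\T)$ with mean $1$, where
  $f$ vanishes for $|\arg z|\leq1$ and $\chi$ is supported in
  $I=\{|\arg z|\leq\frac12\}$. Integrals over $\T$ are normalized. Put
  $$ g(z)=\kappa_n\sum_{|l|<n}\hat f(l)\,z^l\,q_{n+l},\quad z\in\T, $$
  where $\kappa_n\asymp1$ is chosen so that $\|g(z)\|_2=1$ for all
  $z$. Since $\hat f$ decreases rapidly, both $g(z)$ and its angular
  derivative have $L^2$-norm $O(1)$, $L^4$-norm $O(n^{1/4})$ and
  operator norm $O(n)$. The mean of $g$ is $\kappa_nq_n$, so
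  $\int\|g(z)\|_4^4\,dz\gtrsim n$ by~\eqref{Peak}. Hence
  \begin{equation}
    \label{Large}
    \|g(z)\|_4^4\gtrsim n\quad\text{on a subset of $\T$ of measure}\gtrsim1.
  \end{equation}
  On the other hand,
  \begin{equation}
    \label{Small}
    \|g(z)\|_4\lesssim1,\quad z\in I.
  \end{equation}
  To see this, define $r_k(\theta)$ for all $k\in\Z$
  by~\eqref{Spherical}, and let $b=e^{i\theta}-\frac12e^{-i\theta}$.
  Then
  $$ \sum_{l\in\Z}\hat f(l)z^l\,r_{n+l}(\theta)
  =\frac{b\,e^{2in\theta}f(ze^{2i\theta})
    -\bar b\,e^{-2in\theta}f(ze^{-2i\theta})}{2i\sin\theta}. $$
  For $z\in I$, the numerator vanishes when $\theta$ is within
  $\frac14$ of $0$ or $\pi$, so the sum is $O(1)$. The terms with
  $|l|\geq n$ also contribute $O(1)$, as $|r_k(\theta)|\lesssim1+|k|$.
  Removing them and applying $\Pi$ gives~\eqref{Small}.

  Next we multiply free copies. For free positive $\alpha,\beta$ of
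  trace $1$, the moment formulae of free probability~\cite{NS} give
  $$ \tau((\alpha\beta)^2)=\tau(\alpha^2)+\tau(\beta^2)-1, $$
  $$ \tau((\alpha\beta)^3)=\tau(\alpha^3)+\tau(\beta^3)-1
  +3\bigl(\tau(\alpha^2)-1\bigr)\bigl(\tau(\beta^2)-1\bigr). $$
  By induction, if $x=g_1\cdots g_n$ with $g_i\in\cL E_i$ and
  $\|g_i\|_2=1$, then $\|x\|_2=1$ and
  \begin{equation}
    \label{Moments}
    \|x\|_4^4=1+\sum_i\bigl(\|g_i\|_4^4-1\bigr),\qquad
    \|x\|_6^6\leq\sum_i\|g_i\|_6^6+\tfrac32\|x\|_4^8.
  \end{equation}
  Let $x(z)=g_1(z)\cdots g_n(z)=\sum_dx_dz^d$, where $g_i$ is the copy
  of $g$ in $E_i$. The coefficient $x_d$ is supported on the words
  with $\frac12\sum|h_i|=n^2+d$. By~\eqref{Moments},
  $\|x(z)\|_4^4\lesssim n^2$ and $\|x(z)\|_6^6\lesssim n^4$ for all
  $z$. On the set in~\eqref{Large} we have $\|x(z)\|_4^4\gtrsim n^2$,
  and H\"older's inequality between $L^p$ and $L^6$ gives
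  $\|x(z)\|_p^p\gtrsim n^{p-2}$ there. Thus
  \begin{equation}
    \label{XLower}
    \Bigl(\int_\T\|x(z)\|_p^p\,dz\Bigr)^{1/p}\gtrsim n^{2\gamma}.
  \end{equation}
  The angular derivative $x'(z)$ is a sum of $n$ free products, each
  with $L^2$-norm $O(1)$ and $L^4$-norm $O(n^{1/2})$. H\"older's
  inequality between $L^2$ and $L^4$ gives
  \begin{equation}
    \label{XLip}
    \|x(z)\|_p\lesssim n^{2\gamma},\qquad\|x'(z)\|_p\lesssim n^{1+2\gamma}.
  \end{equation}

  We now bring in the generators $u_j$ and $v_k$. Let
  $\mathcal M=\cL(E_1*\cdots*E_n)$. For a matrix
  $X\in M_J(\mathcal M)$, put $X^\sharp=\sum_{j,k}u_jX_{jk}v_k$. With
  the unnormalized trace on $M_J$,
  \begin{equation}
    \label{Sharp}
    \|X\|_p\leq\|X^\sharp\|_p,\qquad
    \|X^\sharp\|_4^4\leq\|X\|_4^4+2\|X\|_2^4.
  \end{equation}
  For the first inequality, let $\mathcal E$ be the conditional
  expectation onto $\mathcal M$. The map
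  $x\mapsto[\mathcal E(u_j^*xv_k^*)]$ sends $X^\sharp$ to $X$. It is
  contractive on $L^2$. It is also contractive on $L^\infty$, being a
  compression by the isometries $(\xi_j)\mapsto\sum u_j\xi_j$ and
  $(\xi_k)\mapsto\sum v_k^*\xi_k$ defined on $L^2(\mathcal M)^J$. Now
  interpolate. For the second, put $y_j=\sum_kX_{jk}v_k$. The terms
  $y_j^*u_j^*u_{j'}y_{j'}$, $j\neq j'$, of $|X^\sharp|^2$ have
  $L^2$-norm $\|y_j\|_2\|y_{j'}\|_2$. They are orthogonal to each other
  and to $\sum y_j^*y_j$. Hence
  $$ \|X^\sharp\|_4^4\leq\sum_{j,j'}\|y_jy_{j'}^*\|_2^2+\|X\|_2^4. $$
  Expanding $y_jy_{j'}^*$ in the $v_k$ in the same way bounds the last
  sum by $\|XX^*\|_2^2+\|X\|_2^4$.

  For a continuous function $F:\T\to\mathcal M$, let
  $\mathcal T(F)=[\hat F(j-k)]_{j,k=1}^J$. Take $J=Kn$, with a
  constant $K$ chosen below, and set $y=\mathcal T(\chi x)^\sharp$. On
  the support of $u_jx_dv_k$ we have $\ell=\ell_0+d-(j-k)$. Since
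  $\hat\chi(0)=1$, it follows that $Py=\mathcal T(x)^\sharp$.

  We have $\|\mathcal T(F)\|_q^q\leq J\int\|F\|_q^q$ for $q=2$ by
  Parseval's identity, and then for $q=4$ because
  $\mathcal T(F)^*\mathcal T(F)\leq\mathcal T(F^*F)$.
  By~\eqref{Small} and~\eqref{Moments}, $\|x(z)\|_4^4\lesssim n$ on
  the support of $\chi$. So~\eqref{Sharp} yields
  \begin{equation}
    \label{YUpper}
    \|y\|_p\leq\|y\|_4\lesssim(Jn+J^2)^{1/4}\lesssim J^{1/2}.
  \end{equation}

  Finally, the vectors $J^{-1/2}(z^{-j})_{j=1}^J$ form an orthonormal
  basis as $z$ runs over a coset of the $J$-th roots of unity. In this
  basis, the diagonal entries of $\mathcal T(x)$ are the Fej\'er means
  $\sigma_Jx(z)$. Passing to the diagonal and averaging over the
  cosets, we obtain
  $$ \|Py\|_p^p\geq\|\mathcal T(x)\|_p^p\geq J\int_\T\|\sigma_Jx(z)\|_p^p\,dz. $$
  By~\eqref{XLip},
  $\|x(ze^{i\theta})-x(z)\|_p\lesssim n^{2\gamma}(n|\theta|)^{1/2}$.
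  The Fej\'er kernel integrates $|\theta|^{1/2}$ to $O(J^{-1/2})$, so
  $\|\sigma_Jx(z)-x(z)\|_p\lesssim K^{-1/2}n^{2\gamma}$. In view
  of~\eqref{XLower}, a large $K$ independent of $n$ gives
  $\|Py\|_p\gtrsim J^{1/p}n^{2\gamma}$. Comparing with~\eqref{YUpper},
  we get $\|Py\|_p/\|y\|_p\gtrsim J^{-\gamma}n^{2\gamma}\gtrsim n^\gamma$.
\end{proof}

It remains to assemble the functions $m_N$ into a single symbol.

\begin{proof}[Proof of Theorem~\ref{Main}]
  For $\alpha\in\ell^1$, put $m^\alpha=\sum_{N\geq1}\alpha_Nm_N$. The
  series converges uniformly, and all its derivatives converge locally
  uniformly, so $m^\alpha$ is bounded and smooth. By
  Theorem~\ref{Upper}, it is a completely bounded multiplier of
  $L^p(\cL G)$ for every $3/2<p<3$.

  For integers $j,k\geq1$, the set
  $$ \bigl\{\alpha\in\ell^1:\ \|m^\alpha|_H\|_{M_{2+1/k}(H)}\leq j\bigr\} $$
  is closed and absolutely convex. If it had an interior point, it
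  would contain a ball around $0$, contrary to Theorem~\ref{Lower}. By
  Baire's theorem, some $\alpha$ lies in none of these sets. Put
  $m=m^\alpha$. If $m|_H$ were a multiplier for some $p\neq2$, then by
  duality and interpolation with $L^2$ it would be one for $2+1/k$
  with $k$ large. This contradicts the choice of $\alpha$.
\end{proof}

\end{document}
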